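\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{From non-overlapping particles to congested transport in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the continuity equation with hard congestion from a system of non-overlapping particles, in any dimension $d\ge2$ and for any convex shape. The deterministic dynamics has no such limit in general, and we perturb it in two ways: we add a Brownian noise of vanishing intensity, and we relocate a vanishing fraction of the particles, chosen among those which nearly touch a neighbor. The maximal density in the limit is that of the best packing by translates of the particle. At fixed noise we obtain the nonlinear diffusion equation driven by the thermodynamic pressure of the hard-core gas, at all densities and with no assumption on phase transitions. Without relocations, we prove that this second limit holds as long as a moment of the size of near-contact clusters stays bounded.
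\end{abstract}

\maketitle

\section{Introduction}

We study the overdamped motion of $N$ identical rigid particles in $\R^d$, $d\ge2$. Each of them tries to follow a bounded Lipschitz velocity field $U$, and no two may overlap. The $i$-th particle occupies the set $x_i+\e S$, where $S$ is a convex body and $\e=N^{-1/d}$, so that the occupied volume does not depend on $N$. Let $\|\cdot\|$ be the norm whose open unit ball $K$ is the interior of $S-S$. The constraint is
\begin{equation}\label{eq:constraint}
\|x_i-x_j\|\ge\e,\qquad\forall i\ne j,
\end{equation}
and the model of Maury and Venel \cite{MV11} reads
\begin{equation}\label{eq:det}
\dot x_i=U(x_i)+\sum_{j\ne i}\lambda_{ij}\,n_{ij},\qquad \lambda_{ij}=\lambda_{ji}\ge0,\qquad \lambda_{ij}\,(\|x_i-x_j\|-\e)=0,
\end{equation}
where $n_{ij}$ is a (sub)gradient of the norm at $x_i-x_j$. Its macroscopic counterpart is the congested transport equation of \cite{MRS10,MRSV11},
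\begin{equation}\label{eq:macro}
\partial_t\rho+\dv(\rho U)=\Delta p,\qquad 0\le\rho\le1,\quad p\ge0,\quad p(1-\rho)=0 .
\end{equation}
We dilate $S$ once and for all so that the densest packings by translates of $S$ have one particle per unit volume. The value $\rho=1$ then corresponds to the volume fraction $\pi/\sqrt{12}$ for disks, $\pi/\sqrt{18}$ for balls in $\R^3$, and $1$ for cubes.

\medskip

In dimension one, Kim, Mellet and Wu \cite{KMW} proved that the empirical measure
\[
\rho_N(t)=\frac1N\sum_{i=1}^N\delta_{x_i(t)}
\]
converges to the solution of \eqref{eq:macro}. They pointed out, following \cite[Section 5]{MRSV11}, that this should not be expected when $d\ge2$, where packed clusters have a geometry of their own. Indeed \eqref{eq:det} can jam at an arbitrarily low density, which is not determined by the macroscopic data (see Appendix \ref{app:example}). The purpose of this paper is to show that a vanishing perturbation of \eqref{eq:det} restores the limit, in every dimension and for every $S$, while \eqref{eq:constraint} holds exactly at all times.

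The perturbation has two parts. First, we add independent Brownian motions of intensity $\theta>0$:
\begin{equation}\label{eq:sde}
\mathrm{d}x_i=U(x_i)\dd t+\sqrt{2\theta}\dd B_i+\sum_{j\ne i}n_{ij}\dd L_{ij},
\end{equation}
where $L_{ij}=L_{ji}$ increases only when $i$ and $j$ touch. This is a diffusion with normal reflection on the boundary of \eqref{eq:constraint}. Second, we let particles escape from a crush. Fix a small $\eta>0$, and link two particles when $\|x_i-x_j\|<(1+\eta)\e$. The connected components of this graph are called \emph{clusters}, and $m_i$ is the number of particles in the cluster of $i$. Let $\mathcal B$ be the centered Euclidean ball of volume $2|K|$. The \emph{relocation rule} is the following:
\begin{equation}\label{eq:rule}
\begin{array}{c}
\text{at rate $(m_i-1)^d$, particle $i$ draws $y$ uniformly in $\mathcal B$,}\\
\text{and moves to $x_i+y$ if this creates no overlap.}
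\end{array}
\end{equation}
We will see that when $\eta$ is small, this rule affects only a small fraction of the particles during the whole evolution. All the others obey \eqref{eq:sde} from beginning to end.

\medskip

Let us first explain formally why \eqref{eq:macro} should appear. A Brownian particle travels its own size in a time $\e^2/\theta$, so the system should look locally like the hard-core gas at equilibrium. At activity $z>0$ the pressure of this gas is
\begin{equation}\label{eq:Pi}
\Pi(z)=\lim_{\Lambda\uparrow\R^d}\frac{\log Z(\Lambda,z)}{|\Lambda|},\qquad
Z(\Lambda,z)=\sum_{n\ge0}\frac{z^n}{n!}\big|\{X\in\Lambda^n:\|x_i-x_j\|>1\ \forall i\ne j\}\big| .
\end{equation}
The limit exists, and is the same, along all van Hove sequences \cite[Chapter 3]{Ru69}. Density and pressure are related by the \emph{equation of state}
\begin{equation}\label{eq:graph}
\G=\{(0,0)\}\cup\Big\{(\varrho,\Pi(z)):\ z>0,\ \ \Pi(z')\ge\Pi(z)+\varrho\log\frac{z'}z\ \ \forall z'>0\Big\}.
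\end{equation}
This is a monotone graph, on which a first order phase transition would appear as a flat piece. If the contact forces can be replaced by their equilibrium averages, we obtain
\begin{equation}\label{eq:diff}
\partial_t\rho+\dv(\rho U)=\Delta p,\qquad(\rho,p/\theta)\in\G .
\end{equation}
As $\theta\to0$, the pressure $p=\theta\Pi(z)$ can remain positive only if $z\to\infty$, which forces $\rho\to1$. This is \eqref{eq:macro}.

\begin{definition}[Weak solutions]\label{def:weak}
A weak solution of \eqref{eq:macro} or \eqref{eq:diff} on $[0,T]$ consists of a narrowly continuous curve of probability densities $\rho(t)$ with bounded first moments and a function $p\in L^2(0,T;H^1(\R^d))$, such that the equation holds in the sense of distributions and the relation between $\rho$ and $p$ holds almost everywhere.
\end{definition}

Throughout, $\rho^0$ is a probability density with finite first moment. There is a unique weak solution starting from $\rho^0$ if $\rho^0\le1$ in the case of \eqref{eq:macro}, and if $\|\rho^0\|_{L^\infty}<1$ in the case of \eqref{eq:diff} (Appendix \ref{app:pde}). The initial positions are drawn from a symmetric probability density $f_N^0\in L^2(\R^{dN})$, which is supported in \eqref{eq:constraint}, has a finite first moment, and satisfies
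\begin{equation}\label{eq:init}
\frac1N\int f_N^0\Big(\log f_N^0+2\sum_{i}|x_i|\Big)\dd X\le\frac{C_0}\theta .
\end{equation}
No closeness to local equilibrium is required. We take $\theta\in(0,\frac12]$ and $\eta\in(0,\eta_0]$, where $\eta_0\in(0,1)$ depends only on $d$ and $S$. In the statements below, $C$ depends only on $d,S,U,T$ and $C_0$.

\begin{theorem}[Convergence to congested transport]\label{thm:main}
Consider the system \eqref{eq:sde}--\eqref{eq:rule} under assumption \eqref{eq:init}. The expected number of relocations during $[0,T]$ is at most $CN/(\theta|\log\eta|)$. If $(\rho,p)$ is the weak solution of \eqref{eq:macro} starting from $\rho^0\le1$, then
\begin{equation}\label{eq:main}
\sup_{t\le T}\E\|\rho_N(t)-\rho(t)\|_{H^{-d}}^2\le C\Big(\E W_1(\rho_N(0),\rho^0)+\frac1{\theta|\log\eta|}+\theta|\log\theta|\Big)+o(1)
\end{equation}
as $N\to\infty$. The parameters $\theta$ and $\eta$ may depend on $N$, provided that they stay bounded away from zero.
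\end{theorem}

Here $W_1$ is the Wasserstein distance. Convergence of probability measures to $\rho(t)$ in $H^{-d}(\R^d)$ is equivalent to narrow convergence.

We can now remove both perturbations as $N\to\infty$, starting from arbitrary configurations, jammed or not. Let $(x_i^0)_{i\le N}$ satisfy \eqref{eq:constraint}, with empirical measures converging to $\rho^0$ in $W_1$. We label these points at random and loosen them slightly:
\begin{equation}\label{eq:loosen}
x_i(0)=(1+2\theta)x_i^0+\theta\e\,\xi_i,\qquad \xi_i\text{ independent and uniform in }K .
\end{equation}
Let $f(t)$ be the density of $(x_i(t))_{i\le N}$ on $\Omega_N=\{X:\|x_i-x_j\|>\e\ \forall i\neq j\}$, and define a vector measure $\mathbf P_N$ by
\[
\langle\mathbf P_N,\xi\rangle=\frac\theta N\sum_i\int_0^T\!\!\int_{\Omega_N}\xi(t,x_i)\cdot\nabla_if\dd X\dd t .
\]
For smooth $S$, Green's formula identifies $\theta\nabla\E\rho_N-\mathbf P_N$ with the mean density of the contact forces. Thus $\mathbf P_N$ is the discrete pressure gradient.

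\begin{corollary}[Vanishing perturbation]\label{cor:joint}
There is a sequence $\underline\theta_N\to0$ with the following property. Let $\theta=\theta_N\to0$ with $\theta_N\ge\underline\theta_N$, let $\eta=e^{-1/\theta_N^2}$, and start from \eqref{eq:loosen}. Then the expected fraction of relocated particles is $O(\theta_N)$,
\[
\sup_{t\le T}\E\|\rho_N(t)-\rho(t)\|_{H^{-d}}^2=O(\theta_N|\log\theta_N|),\qquad\text{and}\qquad \mathbf P_N\to\nabla p\ \text{ in }\mathcal D'((0,T)\times\R^d),
\]
where $(\rho,p)$ is the weak solution of \eqref{eq:macro} starting from $\rho^0$.
\end{corollary}

The intermediate step \eqref{eq:diff} of the formal argument is also valid.

\begin{theorem}[Convergence at fixed noise]\label{thm:fixed}
In the setting of Theorem \ref{thm:main}, let $\theta$ be independent of $N$, let $\|\rho^0\|_{L^\infty}<1$, and let $(\rho,p)$ be the weak solution of \eqref{eq:diff}. Then \eqref{eq:main} holds without the term $\theta|\log\theta|$.
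\end{theorem}

Letting $\eta\to0$ slowly, we obtain the hydrodynamic limit of Brownian hard particles at all densities, at the cost of $o(N)$ relocations. The relocations are needed only to bound the cluster moment
\[
Q(X)=\frac1N\sum_{i=1}^Nm_i^d .
\]
Local equilibrium is produced by the Brownian motions alone. Our last result makes this precise: for the unmodified system, the limit can fail only if $Q$ blows up for every $\eta$.

\begin{theorem}[The system without relocations]\label{thm:pure}
Let $X(t)$ solve \eqref{eq:sde} with a fixed $\theta$ and no relocation. Assume \eqref{eq:init}, $\E W_1(\rho_N(0),\rho^0)\to0$ and $\|\rho^0\|_{L^\infty}<1$, and let $(\rho,p)$ solve \eqref{eq:diff}. Then for every fixed $\eta$,
\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \E\Big[e^{-\int_0^tQ(X(s))\dd s}\,\|\rho_N(t)-\rho(t)\|^2_{H^{-d}}\Big]=0 .
\]
In particular, if the random variables $\int_0^TQ(X(s))\dd s$ are tight for one value of $\eta$, then $\rho_N(t)\to\rho(t)$ in probability.
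\end{theorem}

The closest earlier results are the following. Besides \cite{KMW}, the limit is known in dimension one for Brownian hard rods, by Rost \cite{Ro84} and Gavish, Nyquist and Peletier \cite{GNP}. These proofs rely on the ordering of the particles. For $d\ge2$, Bruna and Chapman \cite{BC12} found the first correction to the heat equation by a formal expansion at small volume fraction. For smooth short-range potentials, Varadhan \cite{V91} proved the analogue of \eqref{eq:diff} when $d=1$, and Uchiyama \cite{U00} treated higher dimensions under a moment hypothesis on the dynamics; see also \cite{BL99}. Kim and Park \cite{KP26} recently derived \eqref{eq:macro} in every dimension from soft particles, each of which interacts with a diverging number of neighbors (see \cite{KMWs} for a survey of such models). We know of no published derivation of \eqref{eq:macro} or \eqref{eq:diff} from non-overlapping particles in dimension $d\ge2$.

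\medskip

Hard particles present two difficulties. The contact forces are measures on the boundary of $\Omega_N$, rather than functions of the configuration. Moreover, when the particles outside a box are frozen, the configurations inside the box need not form a connected set, even at low density \cite{K12}. A small entropy production therefore does not by itself imply local equilibrium.

We deal with the first difficulty by attaching to each particle a point $\bar x_i$ which is the same for particles in contact. Vector fields evaluated at the points $\bar x_i$ are tangent to the boundary, and the matrix $\partial\bar x_i/\partial x_i$ takes over the role of the stress. For the second, we use the fact that pushing all points radially away from a center by the same amount decreases no distance, whatever the norm. When the clusters are not too large this displacement can be localized, and it lets a particle plough through a packing of any density.

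The rest of the argument adapts known ideas. Local equilibrium is deduced from the entropy production as in Guo, Papanicolaou and Varadhan \cite{GPV88}. The passage from an exchange symmetry to Gibbs measures goes back to Georgii \cite{G79}; see \cite{FR06} for the equilibrium measures of Brownian balls. The stress is identified through linear deformations, as in the virial theorems of \cite{V91,U00}. Finally, we compare the particles with the solution in $\dot H^{-1}$, as was done for Ginzburg--Landau models in \cite{CY92,FS97} and for incompressible limits in \cite{DDP23}.

\medskip

Section \ref{sec:micro} contains the estimates at fixed $N$. In Section \ref{sec:local} we show that local limits are mixtures of Gibbs measures, and in Section \ref{sec:pressure} we compute their stress. The three theorems are proved in Section \ref{sec:proof} and the corollary in Section \ref{sec:joint}.

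\begin{remark}
We do not know how to bound $Q$ without the rule \eqref{eq:rule}, so we do not obtain an unconditional limit for \eqref{eq:sde} alone. The sequence $\underline\theta_N$ comes from a compactness argument and is not explicit. The particles translate but do not rotate.
\end{remark}

\section{The microscopic model}\label{sec:micro}

\subsection{The forward equation and its entropy}
Write $X^{i,y}$ for the configuration $X$ with $x_i$ replaced by $x_i+y$. The generator of \eqref{eq:rule} is
\[
\mathcal JG(X)=\sum_i\frac{(m_i-1)^d}{|\mathcal B|}\int_{\mathcal B}\one_{\Omega_N}(X^{i,y})\big(G(X^{i,y})-G(X)\big)\dd y .
\]
By a solution of \eqref{eq:sde}--\eqref{eq:rule} we mean the Markov process whose density $f$ satisfies
\begin{equation}\label{eq:FP}
\frac{\mathrm d}{\mathrm dt}\int_{\Omega_N}fG=\sum_i\int_{\Omega_N}\big(fU(x_i)-\theta\nabla_if\big)\cdot\nabla_iG+\int_{\Omega_N}f\,\mathcal JG,\qquad\forall G\in H^1(\Omega_N).
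\end{equation}
(For balls, the reflected diffusion is constructed pathwise in \cite{ST86}.) For fixed $N$ the operator $\mathcal J$ is bounded on every $L^q(\Omega_N)$. Lions' theorem thus gives a unique solution $f\in C([0,T];L^2)\cap L^2(0,T;H^1)$, which is a symmetric probability density at each time. We only use \eqref{eq:FP} in the proofs.

For Theorem \ref{thm:pure} we take instead $\mathcal JG=-QG$, and call this the \emph{killed case}. Then $f\ge0$ has mass at most one, and the Feynman--Kac formula says that $\int f(t)G$ is the expectation of $e^{-\int_0^tQ}G(X(t))$ for the process without relocations. In both cases we set
\[
\E_tG=\int_{\Omega_N}f(t)G,\qquad M(t)=\frac1N\E_t\sum_i|x_i|,\qquad\mathcal I(t)=\frac1N\int_{\Omega_N}\frac{|\nabla f|^2}f .
\]
The mean rate of relocation per particle is
\[
\mathcal R(t)=\frac1N\E_t\sum_i\frac{(m_i-1)^d}{|\mathcal B|}\int_{\mathcal B}\one_{\Omega_N}(X^{i,y})\dd y,
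\]
and we put $\mathcal R=0$ in the killed case.

\begin{proposition}[Uniform estimates]\label{prop:entropy}
In both cases,
\[
\sup_{t\le T}M(t)+\int_0^T\big(\theta\,\mathcal I+|\log\eta|\,\mathcal R+\E_tQ\big)\dd t\le\frac C\theta .
\]
\end{proposition}

\begin{proof}
Let $h=\frac1N\int f\log f$. Put $s(X)=\sum_i|x_i|+C_1N$, with $C_1$ so large that $\int e^{-s}\le e^{-N}$. The elementary inequality
\begin{equation}\label{eq:young}
-f\log f\le sf+e^{-s}
\end{equation}
gives $h+2M\ge M-C$. We differentiate $h+2M$ by testing \eqref{eq:FP} with $\log f+2\sum_i|x_i|$. As usual, this is justified by using $\log(1+f/\delta)$, truncating $|x_i|$, and letting $\delta\to0$. The drift and the diffusion contribute at most
\[
-\theta\mathcal I+(\|U\|_{L^\infty}+2\theta)\sqrt{\mathcal I}+2\|U\|_{L^\infty}\le-\frac\theta2\mathcal I+\frac C\theta .
\]

Consider the relocations. The other particles exclude a volume at most $N\e^d|K|=|\mathcal B|/2$, so each attempt succeeds with probability at least $\frac12$. Hence
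\begin{equation}\label{eq:QR}
\E_tQ\le C(1+\mathcal R).
\end{equation}
The relocations contribute at most $C\mathcal R$ to $M'$. To estimate their contribution to $h'$, we use $\log u\le u/\eta-|\log\eta|$ with $u=f(X^{i,y})/f(X)$, and exchange $X$ and $X^{i,y}$ in the first term. This gives the bound
\begin{equation}\label{eq:jumpent}
-|\log\eta|\,\mathcal R+\frac1{\eta N|\mathcal B|}\E_t\sum_i\int_{\mathcal B}\one_{\Omega_N}(X^{i,y})\big(m_i(X^{i,y})-1\big)^d\dd y .
\end{equation}
In $X^{i,y}$ particle $i$ is linked to at most $5^d$ particles $j$, and $m_i(X^{i,y})-1$ is at most the sum of $m_j(X)$ over these. Therefore the integrand is at most
\[
C\sum_{j\ne i}m_j(X)^d\,\one\{\e<\|x_i+y-x_j\|<(1+\eta)\e\}.
\]
Each of these shells has volume at most $C\eta/N$, so the last term of \eqref{eq:jumpent} is at most $C\E_tQ$. With \eqref{eq:QR} we arrive at
\[
(h+2M)'\le-\frac\theta2\mathcal I-(|\log\eta|-C_2)\mathcal R+\frac C\theta,
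\]
where $C_2$ depends only on $d$ and $S$. We choose $\eta_0=e^{-2C_2-1}$ and integrate in time.

In the killed case, the loss of mass gives $\int_0^T\E_tQ\dd t\le1$. By \eqref{eq:young} and $Q\le N^d$, the killing contributes to $(h+2M)'$ the amount
\[
-\frac1N\int Qf\Big(\log f+1+2\sum_i|x_i|\Big)\le C_1\E_tQ+N^{d-1}e^{-N},
\]
and we conclude in the same way.
\end{proof}

In particular $f\in L^1(0,T;W^{1,1}(\Omega_N))$. By truncation, \eqref{eq:FP} extends to all Lipschitz functions $G$.

\subsection{A discrete stress}
From here until the end of Section \ref{sec:pressure}, $\eta\in(0,1)$ is fixed and constants may depend on it. We first use $\e$ as the unit of length.

A \emph{packing} is a set $X\subset\R^d$ whose points are at mutual $\|\cdot\|$-distance at least $1$. Packings form a compact metrizable space $\mathcal X$ for the vague topology. For $x\in X$, let $C_s(x)$ be the component of $x$ when points at distance less than $1+s$ are linked. The cluster of $x$ is $C_\eta(x)$, and $m(x)$ is its cardinality. If $m(x)<\infty$ we define
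\begin{equation}\label{eq:anchor}
\bar x=\frac4\eta\int_{\eta/4}^{\eta/2}\min C_s(x)\dd s,\qquad\sigma(x,X)=\frac{\partial\bar x}{\partial x}\in\R^{d\times d}.
\end{equation}
The minimum is taken in each coordinate separately, and the derivative is taken with the other points fixed.

Call a packing \emph{generic} if its clusters are finite, no two points share a coordinate, the norm is differentiable at all differences of distinct points, and the distances between pairs of points differ from each other and from $1+\eta/4$ and $1+\eta/2$. Almost every finite packing is generic.

\begin{lemma}\label{lem:anchor}
The following hold.
\begin{enumerate}
\item[(a)] $|\bar x-x|\le Cm(x)$, and $\bar x=\bar y$ whenever $\|x-y\|<1+\eta/4$.
\item[(b)] If every point is moved by at most $\delta\le\eta/16$, then $\bar x$ moves by at most $Cm(x)\delta$, and its new value depends only on the new positions of the points of $C_\eta(x)$. In particular $|\sigma(x,X)|\le Cm(x)$.
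\item[(c)] For $\varphi\in C_c(\R^d)$, the function $\sum_{x\in X}\varphi(x)\sigma(x,X)$ is defined and continuous on the set of generic packings.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b), the new component at level $s$ contains the particles of $C_{s-2\delta}(x)$ and is made of particles of $C_{s+2\delta}(x)$. Let $u(s)$ be one coordinate of $\min C_s(x)$, and $\tilde u(s)$ its new value. Then
\[
u(s+2\delta)-C\delta\le\tilde u(s)\le u(s-2\delta)+C\delta .
\]
The oscillation of $u$ on $(0,\eta)$ is at most $Cm(x)$, and (b) follows by integrating in $s$.

Near a generic packing, the order of the relevant distances and coordinates does not change. So $\bar x$ is a fixed polynomial in the coordinates and the mutual distances of the points of $C_\eta(x)$. The gradient of a convex function is continuous on the set where it exists, which gives (c).
\end{proof}

For $X\in\Omega_N$ we apply \eqref{eq:anchor} to $X/\e$ and scale back. This produces points $\bar x_i$ and matrices $\sigma_i=\partial\bar x_i/\partial x_i$ with
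\begin{equation}\label{eq:anchorbd}
|\bar x_i-x_i|\le C\e m_i,\qquad|\sigma_i|\le Cm_i .
\end{equation}
They allow us to integrate by parts without boundary terms.

\begin{lemma}\label{lem:ibp}
Let $\zeta:\R^d\times\Omega_N\to\R^d$ be $C^1$, bounded and with bounded derivatives, and let $W_i(X)=\zeta(\bar x_i,X)$. Then for all $g\in W^{1,1}(\Omega_N)$,
\[
\sum_i\int_{\Omega_N}\nabla_ig\cdot W_i=-\int_{\Omega_N}g\dv W .
\]
\end{lemma}

\begin{proof}
The field $W$ is bounded and locally Lipschitz, with bounded derivative. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set $\Theta=\prod_{i<j}\chi((\|x_i-x_j\|-\e)/\delta)$. Then $\Theta g\in W^{1,1}(\R^{dN})$ vanishes near $\partial\Omega_N$, so the formula holds for $\Theta g$. If $\delta<\eta\e/8$, Lemma \ref{lem:anchor}(a) shows that $W_i=W_j$ wherever the factor of index $(i,j)$ has a nonzero gradient. Hence $W\cdot\nabla\Theta=0$, and we can let $\delta\to0$.
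\end{proof}

\section{Local limits as $N\to\infty$}\label{sec:local}

For a packing $Y$, let $\F(Y)=\{x:\|x-y\|>1\ \forall y\in Y\}$ be the set of free positions. A stationary probability measure $\nu$ on $\mathcal X$ is a \emph{Gibbs measure} with activity $z\ge0$ if
\begin{equation}\label{eq:GNZ}
\int\sum_{x\in X}\varphi(x,X\setminus x)\dd\nu=z\int\!\!\int_{\F(X)}\varphi(x,X)\dd x\dd\nu
\end{equation}
for all measurable $\varphi\ge0$. This section shows that such measures describe the system at the scale of the particles.

\subsection{Moving a particle through a packing}
We again use $\e$ as the unit of length, and write $\Omega$ for $\Omega_N/\e$. For $c\in\R^d$ and $a\ge0$, let
\[
T_{c,a}(y)=y+a\,\frac{y-c}{\|y-c\|},\qquad y\ne c .
\]
This map is injective, and polar coordinates show that its Jacobian is $(1+a/\|y-c\|)^{d-1}$. It also satisfies
\begin{equation}\label{eq:expand}
\|T_{c,a}(y)-T_{c,a}(y')\|\ge\|y-y'\| .
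\end{equation}
To see this, assume that $c=0$, and apply the triangle inequality to the identity
\[
T_{0,a}(y)-T_{0,a}(y')=\Big(1+\frac a{\|y'\|}\Big)(y-y')-\frac a{\|y'\|}\big(\|y\|-\|y'\|\big)\frac y{\|y\|}.
\]

We localize this displacement with the help of the gaps between clusters. Let $R\ge100/\eta$ be an integer. We call a packing \emph{loose} if every cluster meeting $2RK$ has at most $\eta R/100$ points. A subset of a loose packing is loose. For $g\in W^{1,1}(\Omega)$ we put
\[
|\nabla g|_R=\sum_i\one_{\{\|x_i\|<4R\}}|\nabla_ig| .
\]

\begin{lemma}\label{lem:plough}
Let $g\in W^{1,1}(\Omega)$ be symmetric and nonnegative. There is a constant $C_R$, independent of $N$ and $g$, such that the following hold.
\begin{enumerate}
\item[(a)] With $Y$ ranging over labeled packings of $N-1$ points,
\[
N\int_{Y\text{ loose}}\iint_{x,y\in\F(Y)\cap(R-1)K}|g(x,Y)-g(y,Y)|\dd x\dd y\dd Y\le C_R\int_\Omega|\nabla g|_R .
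\]
\item[(b)] To almost every loose $X\in\Omega$ we can associate $X^*\in\Omega$, equal to $X$ outside $4RK$ and with $0\in\F(X^*)$, so that for all measurable $\psi:\Omega\to[0,1]$,
\[
\int_{X\text{ loose}}\psi(X^*)g(X)\dd X\le C_R\int_\Omega\psi g+C_R\int_\Omega|\nabla g|_R .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta(s)=\min\{1,(2-s/R)_+\}$. For a loose packing $Y$ without contacts and $y\in Y$, define
\[
a(y)=\vartheta\Big(\Big\lfloor\min_{y'\in C_\eta(y)}\|y'\|\Big\rfloor\Big)\in\Big\{0,\frac1R,\dots,1\Big\},\qquad Y^{c,t}=\big(T_{c,ta(y)}(y)\big)_{y\in Y},
\]
where $c\notin Y$ and $t\in[0,1]$. Clusters meeting $2RK$ have diameter at most $\eta R/50$. Hence $a=1$ in $RK$, $a=0$ outside $3RK$, and $|a(y)-\vartheta(\|y\|)|\le\eta/25$ for all $y$.

We claim that $Y^{c,t}$ is a packing without contacts. For two points of the same cluster this follows from \eqref{eq:expand}. Points $y,y'$ of different clusters are at distance at least $1+\eta$, and by \eqref{eq:expand} their images are at distance at least
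\[
\|y-y'\|-|a(y)-a(y')|\ge\Big(1-\frac1R\Big)\|y-y'\|-\frac{2\eta}{25}>1 .
\]
Moreover $c\in\F(Y^{c,1})$ whenever $\|c\|<R-1$, and $c\in\F(Y^{c,t})$ for all $t$ if $c\in\F(Y)$.

For fixed $c$ and $t$, we can recover $Y$ from $Y^{c,t}$ once we know the amplitudes $a$ of the particles of $Y^{c,t}$ that lie in $4RK$. There are at most $(R+1)^{CR^d}$ possibilities. The change of variables formula therefore gives, for measurable $H\ge0$,
\begin{equation}\label{eq:cov}
\int_{Y\text{ loose}}H(Y^{c,t})\,J_{c,t}(Y)\dd Y\le C_R\int H,\qquad J_{c,t}(Y)=\prod_{y\in Y}\Big(1+\frac{ta(y)}{\|y-c\|}\Big)^{d-1}\ge1 .
\end{equation}

By density we may assume that $g$ is smooth in $\Omega$. For (b), take $X^*=X^{0,1}$ and write
\[
g(X)\le g(X^*)+C\int_0^1|\nabla g|_R(X^{0,t})\dd t .
\]
It remains to multiply by $\psi(X^*)$, integrate, and use \eqref{eq:cov}.

For (a), let $c_s=x+s(y-x)$. Since $d\ge2$, this segment avoids $Y$ for almost every $(x,y,Y)$. We join $(x,Y)$ to $(y,Y)$ inside $\Omega$ by concatenating the paths
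\[
t\mapsto(x,Y^{x,t}),\qquad s\mapsto(c_s,Y^{c_s,1}),\qquad t\mapsto(y,Y^{y,1-t}).
\]
Only particles in $4RK$ move. Their speeds are bounded by $C$ on the first and last paths. On the second one, the image of $y'\in Y$ has speed at most $CRa(y')/\|y'-c_s\|$, which is at most $CRJ_{c_s,1}(Y)$ because $d\ge2$. Consequently
\[
|g(x,Y)-g(y,Y)|\le C_R\int_0^1\Big(|\nabla g|_R(x,Y^{x,s})+J_{c_s,1}(Y)|\nabla g|_R(c_s,Y^{c_s,1})+|\nabla g|_R(y,Y^{y,s})\Big)\dd s .
\]
We integrate in $Y$ using \eqref{eq:cov}, and take $(c_s,y-x)$ as variables in the middle term. By symmetry, the left-hand side of (a) is at most
\[
C_RN\int_\Omega\one_{\{\|x_1\|<R\}}|\nabla g|_R=C_R\int_\Omega\#(X\cap RK)\,|\nabla g|_R .
\]
Since $\#(X\cap RK)\le CR^d$, this proves (a).
\end{proof}

\subsection{The Gibbs property}
We return to the macroscopic unit of length. Let $g_N\in W^{1,1}(\Omega_N)$ be symmetric and nonnegative, with
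\begin{equation}\label{eq:static}
\sup_N\int_{\Omega_N}\Big[\Big(Q+\frac1N\sum_i|x_i|\Big)g_N+\frac1N\sum_i|\nabla_ig_N|\Big]<\infty .
\end{equation}
Note that $Q\ge1$. Given a ball $\mathcal O\subset\R^d$, let $\mu_N$ be the image of $\one_{\mathcal O}(x_0)g_N(X)\dd x_0\dd X$ under the map
\[
(x_0,X)\mapsto\{(x_i-x_0)/\e:i\le N\}\in\mathcal X .
\]
These measures have bounded mass. Constants may now depend on $\mathcal O$ and on the bound \eqref{eq:static}.

\begin{proposition}[Local equilibrium]\label{prop:gibbs}
Every weak limit point $\mu$ of $(\mu_N)$ is a mixture of ergodic Gibbs measures, and $\int\sum_{x\in X\cap K}m(x)^d\dd\mu<\infty$.
\end{proposition}

\begin{proof}
The measure $\mu$ is stationary, since translating $\mathcal O$ by $O(\e)$ changes it by a set of volume $O(\e)$. By \eqref{eq:static},
\begin{equation}\label{eq:moment}
\int\sum_{x\in X\cap RK}m(x)^d\dd\mu_N\le CR^d .
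\end{equation}
The integrand is lower semicontinuous, so the same bound holds for $\mu$. If $X$ is not loose, some cluster has more than $\eta R/100$ points in $3RK$. Markov's inequality then gives
\begin{equation}\label{eq:notloose}
\mu_N(X\text{ is not loose})\le CR^d\,R^{-d-1}=C/R .
\end{equation}
We will apply Lemma \ref{lem:plough} to $g(X)=\e^{dN}g_N(x_0+\e X)$ and integrate over $x_0\in\mathcal O$. By \eqref{eq:static},
\begin{equation}\label{eq:small}
\int_{\mathcal O}\int_\Omega|\nabla g|_R\dd X\dd x_0\le CR^d\,\frac\e N\sum_i\int_{\Omega_N}|\nabla_ig_N|\le C_R\,\e .
\end{equation}

\emph{Step 1: there is free volume.} Let $q_r(X)=|\F(X)\cap rK|/|rK|$, a continuous function on $\mathcal X$. By the ergodic theorem, $q_r(X)$ and $\#(X\cap rK)/|rK|$ have limits $q(X)$ and $\varrho(X)$ as $r\to\infty$, for $\mu$-almost every $X$. Fix $\delta>0$ and let
\[
\psi(X)=\one\{0\in\F(X),\ q_r(X)<2\delta\}.
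\]
For any packing $X$, the set $\{x:\psi(X-x)=1\}$ meets each translate of $\frac r2K$ in a set of volume at most $2\delta|rK|$. It follows that $\int\psi\dd\mu_N\le C\delta$ when $r\e\le1$. If $r$ is large in terms of $R$ and $\delta$, then $\psi(X^*)=1$ for every loose $X$ with $q_r(X)<\delta$. Lemma \ref{lem:plough}(b), \eqref{eq:notloose} and \eqref{eq:small} now yield
\[
\mu(q_r<\delta)\le C/R+C_R\delta .
\]
Letting $r\to\infty$, then $\delta\to0$ and then $R\to\infty$, we find that $q>0$ almost everywhere.

\emph{Step 2: particles and free positions can be exchanged.} Let $H(x,y,Y)$ be continuous and compactly supported on $\R^{2d}\times\mathcal X$. The function
\[
X\mapsto\sum_{x\in X}\int_{\F(X\setminus x)}\big(H(x,y,X\setminus x)-H(y,x,X\setminus x)\big)\dd y
\]
is continuous on $\mathcal X$. Its integral against $g$ equals
\[
N\int\!\!\iint_{\F(Y)^2}H(x,y,Y)\big(g(x,Y)-g(y,Y)\big)\dd x\dd y\dd Y .
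\]
We use Lemma \ref{lem:plough}(a) when $Y$ is loose and \eqref{eq:notloose} when it is not. For large $R$, the integral against $\mu_N$ is then bounded by $C_H(1/R+C_R\e)$. Therefore
\begin{equation}\label{eq:exchange}
\int\sum_{x\in X}\int_{\F(X\setminus x)}H(x,y,X\setminus x)\dd y\dd\mu=\int\sum_{y\in X}\int_{\F(X\setminus y)}H(x,y,X\setminus y)\dd x\dd\mu .
\end{equation}
This is an equality between Radon measures, so it holds for all measurable $H\ge0$.

\emph{Step 3: conclusion.} Take $H=\varphi(x,Y)\one_{rK}(y)/|rK|$, where $\varphi\ge0$ is bounded, has compact support in $x$, and depends only on the part of $Y$ in a bounded set. As $r\to\infty$, \eqref{eq:exchange} becomes
\[
\int q(X)\sum_{x\in X}\varphi(x,X\setminus x)\dd\mu=\int\varrho(X)\int_{\F(X)}\varphi(x,X)\dd x\dd\mu .
\]
This again extends to all measurable $\varphi\ge0$. The ergodic component $\nu_X$ of a configuration $X$ is determined by spatial averages, so it does not change when one point is removed. We may thus multiply $\varphi(x,Y)$ by an arbitrary nonnegative function of $\nu_Y$. Letting $\varphi$ run through a countable determining family, we see that almost every ergodic component satisfies \eqref{eq:GNZ} with $z=\varrho/q$. This number is finite by Step 1.
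\end{proof}

\section{Identification of the pressure}\label{sec:pressure}

\subsection{The equation of state}
We need very little information on $\G$.

\begin{lemma}\label{lem:eos}
The set $\G\cup(\{0\}\times(-\infty,0])$ is a maximal monotone graph, and every $(a,b)\in\G$ satisfies
\begin{equation}\label{eq:eos}
0\le a\le1,\qquad b(1-a)\le Ca\log(2+b),
\end{equation}
with $C$ depending only on $d$ and $S$.
\end{lemma}

\begin{proof}
The function $\Pi$ is convex in $\log z$, and $\Pi(z)\le z$. Our normalization of $S$ gives $\Pi(z)\le\Pi(1)+\log z$ for $z\ge1$. For a lower bound, dilate a densest packing by $1+2s$, and either remove each point or displace it by a vector of $sK$. This gives
\begin{equation}\label{eq:lower}
\Pi(z)\ge(1+2s)^{-d}\log(1+zs^d|K|),\qquad\forall s>0 .
\end{equation}
Hence $\Pi$ is an increasing homeomorphism of $(0,\infty)$. Its slopes in $\log z$ lie in $[0,1]$ and tend to $0$ with $z$. This proves everything except the last inequality in \eqref{eq:eos}.

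Let $b=\Pi(z)$. Taking $z'=1$ in \eqref{eq:graph} and $s=1/\log z$ in \eqref{eq:lower}, we get for large $z$
\[
\log z-C\log\log z\le b\le1+a\log z .
\]
So there is $z_0$ such that $a\ge\frac12$ and $b(1-a)\le C\log(2+b)$ when $z\ge z_0$. For $z\le z_0$, \eqref{eq:lower} gives $b\ge cz$ with $c\in(0,1)$. Taking $z'=cz/2$ in \eqref{eq:graph} yields $b/2\le a\log(2/c)$, which completes the proof.
\end{proof}

\subsection{The stress of a Gibbs measure}
The next result holds for every stationary Gibbs measure, so it is insensitive to phase transitions. The stress is isotropic even though the particles are not.

\begin{proposition}[Virial identity]\label{prop:virial}
Let $\nu$ be a Gibbs measure with activity $z>0$ and density $\varrho$, such that $\int\sum_{x\in X\cap K}m(x)^2\dd\nu<\infty$. Then $(\varrho,\Pi(z))\in\G$ and
\[
\bar\sigma:=\int\sum_{x\in X\cap[0,1)^d}\sigma(x,X)\dd\nu=\Pi(z)\,I .
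\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be a large cube, and let $\lambda_z=\sum_n\frac{z^n}{n!}\,\mathrm dx_1\cdots\mathrm dx_n$, viewed as a measure on the finite subsets of $\Lambda$. By the theorem of Nguyen and Zessin \cite{NZ79}, \eqref{eq:GNZ} implies the following: given $X\setminus\Lambda$, the law of $X\cap\Lambda$ is the normalized restriction of $\lambda_z$ to the packings contained in $\F(X\setminus\Lambda)$. In particular $X$ is almost surely generic. The normalizing constant is at least $Z(\Lambda^-,z)$, where $\Lambda^-$ is $\Lambda$ with a boundary layer of fixed width removed. By Jensen's inequality, for any bounded $H$,
\begin{equation}\label{eq:jensen}
\int H(X\cap\Lambda)\dd\nu\le\log\int_{\text{packings}}e^H\dd\lambda_z-\Pi(z)|\Lambda|+o(|\Lambda|).
\end{equation}
The choice $H(X)=\#X\,\log(z'/z)$ shows that $(\varrho,\Pi(z))\in\G$.

Now fix a matrix $A$ with $|A|\le1$. Let $t>0$ be small and $k=c/t$, where $c>0$ is a small constant. On finite labeled packings $Y$ without contacts whose clusters have at most $k$ points, consider the map
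\[
\Phi(Y)=(y+tA\bar y)_{y\in Y}.
\]
By Lemma \ref{lem:anchor}(a), the image of $y$ is within $Ctk=Cc$ of $(I+tA)y$. If $c$ is small enough, $\Phi$ has the following three properties.

First, $\Phi(Y)$ is a packing. Indeed, pairs at distance less than $1+\eta/4$ keep their difference, and the other pairs stay at distance at least $(1-Ct)(1+\eta/4)-Cc>1$.

Second, $\Phi$ is injective. If $\Phi(Y)=\Phi(Y')$, then the largest distance $\delta$ between corresponding points is at most $Cc\le\eta/16$. Lemma \ref{lem:anchor}(b) then gives $\delta\le Ctk\delta\le\delta/2$, so $\delta=0$.

Third, the differential of $\Phi$ is block diagonal, with one block for each cluster. By Lemma \ref{lem:anchor}(b), a cluster of $m$ points contributes $dm$ eigenvalues, all within $Ctm\le\frac12$ of $1$. The Jacobian $J$ of $\Phi$ therefore satisfies
\begin{equation}\label{eq:jac}
\log J(Y)\ge t\sum_{y\in Y}\tr\big(A\sigma(y,Y)\big)-Ct^2\sum_{y\in Y}m(y)^2 .
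\end{equation}

Split a packing in $\Lambda$ as $Y\cup D$, where $Y$ is the union of its clusters with at most $k$ points. We apply \eqref{eq:jensen} to $H=\log J(Y)+2\,\#D\,\log t$. Let $\Lambda_t$ be the unit neighborhood of $(I+tA)\Lambda$, which contains $\Phi(Y)$. Dropping all constraints on $D$ and changing variables in $Y$, we obtain
\[
\int_{\text{packings}}e^H\dd\lambda_z\le\int J(Y)\,\lambda_z(\mathrm dY)\int t^{2\#D}\lambda_z(\mathrm dD)\le Z(\Lambda_t,z)\,e^{zt^2|\Lambda|}.
\]
We turn to the left-hand side of \eqref{eq:jensen}. Suppose that $x\in X\cap\Lambda$ has $m(x)\le k$ in $X$ and lies at distance more than $Ck$ from $\partial\Lambda$. Then $x\in Y$ and $\sigma(x,Y)=\sigma(x,X)$. The points with $m(x)>k$ have density $O(k^{-2})$, and their contribution to $\sum m(x)$ is $O(k^{-1})$ per unit volume, by the moment assumption. We use \eqref{eq:jac}, divide by $|\Lambda|$ and let $|\Lambda|\to\infty$. This gives
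\[
t\tr(A\bar\sigma)-O(t^2|\log t|)\le\Pi(z)\big(\det(I+tA)-1\big)+zt^2 .
\]
As $t\to0$ we get $\tr(A\bar\sigma)\le\Pi(z)\tr A$. The same holds for $-A$, and the result follows.
\end{proof}

\subsection{Averaged density and stress}
Fix an even mollifier $\phi\ge0$ supported in the Euclidean unit ball, and write $\phi_s=s^{-d}\phi(\cdot/s)$. For $r\ge1$ and $X\in\Omega_N$, set
\[
\rho^r=\phi_{r\e}*\rho_N,\qquad\Sigma^r=\phi_{r\e}*\frac1N\sum_i\sigma_i\delta_{x_i}.
\]
By \eqref{eq:constraint}, $\rho^r$ is bounded by a constant depending only on $S$ and $\phi$. At each point of $\R^d$ we choose, measurably, a pair $(a,b)\in\G$ which minimizes
\[
\mathsf d=|\rho^r-a|+|\Sigma^r-bI| .
\]

\begin{corollary}\label{cor:oneblock}
Assume \eqref{eq:static}. Then $\int g_N\|b\|_{L^2}^2\dd X$ is bounded uniformly in $N$ and $r$, and along a subsequence of $N$,
\[
\lim_{r\to\infty}\limsup_{N\to\infty}\int_{\Omega_N}g_N\big(\|\mathsf d\|_{L^1}+\|\mathsf d\|_{L^{3/2}}+\|\rho^r-a\|_{L^2}^2\big)\dd X=0 .
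\]
\end{corollary}

\begin{proof}
Since $(0,0)\in\G$, \eqref{eq:anchorbd} gives
\[
\mathsf d+b\le C(\rho^r+|\Sigma^r|)\le C\,\phi_{r\e}*\frac1N\sum_im_i\delta_{x_i}.
\]
By the Cauchy--Schwarz inequality and the bound on $\rho^r$, we get $\|\mathsf d\|_{L^2}^2+\|b\|_{L^2}^2\le CQ$. Also $|\rho^r-a|^2\le C\mathsf d$. By interpolation it is thus enough to treat $\|\mathsf d\|_{L^1}$. By \eqref{eq:static} and the Cauchy--Schwarz inequality, the region $\{|x|>n+1\}$ contributes at most $Cn^{-1/2}$ when $r\e\le1$. So we may restrict the integral to a ball $\mathcal O$.

Choose the subsequence so that $\mu_N\to\mu$ for each centered ball $\mathcal O$ of integer radius. We have $\int g_N\|\mathsf d\|_{L^1(\mathcal O)}=\int\mathsf d_r\dd\mu_N$, where
\[
\mathsf d_r(X)=\min_{(a,b)\in\G}\Big(\Big|\sum_{x\in X}\phi_r(x)-a\Big|+\Big|\sum_{x\in X}\phi_r(x)\sigma(x,X)-bI\Big|\Big).
\]
The measures $\mu_N$ are carried by generic packings, and so is $\mu$ by Proposition \ref{prop:gibbs}. On that set $\mathsf d_r$ is continuous, by Lemma \ref{lem:anchor}(c). It is bounded in $L^2(\mu_N)$ by \eqref{eq:moment}. Hence $\int\mathsf d_r\dd\mu_N\to\int\mathsf d_r\dd\mu$. As $r\to\infty$, the two sums converge in $L^1(\mu)$ to the density and the mean stress of the ergodic component, by the mean ergodic theorem. Components with $z=0$ are empty. Propositions \ref{prop:gibbs} and \ref{prop:virial} therefore give $\int\mathsf d_r\dd\mu\to0$.
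\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:fixed} and \ref{thm:pure}}\label{sec:proof}

The expected number of relocations is $N\int_0^T\mathcal R\dd t$, which was estimated in Proposition \ref{prop:entropy}. For the convergence statements, it suffices to show that every sequence $N\to\infty$ has a subsequence along which they hold.

If $\eta$ depends on $N$, we apply the constructions of the previous sections with a fixed lower bound for it. This only makes the clusters smaller. By Proposition \ref{prop:entropy} and the inequality $\frac1N\sum_i\int|\nabla_if|\le\sqrt{\mathcal I}$, the functions $g_N=\int_0^Tf\dd t$ satisfy \eqref{eq:static}. We work along the subsequence given by Corollary \ref{cor:oneblock}. In this section, $o(1)$ denotes a quantity which tends to zero when $N\to\infty$ and then $r\to\infty$, uniformly in $\tau\in[0,T]$. Constants $C$ are again independent of $\theta$ and $\eta$.

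For $w\in L^1\cap L^\infty$, let $v=\nabla(-\Delta)^{-1}w$ be the convolution of $w$ with the gradient of the Newtonian kernel. Then $\dv v=-w$, and the Calder\'on--Zygmund inequality gives
\begin{equation}\label{eq:CZ}
\|v\|_{L^\infty}+\|\nabla v\|_{L^2}+\|\nabla v\|_{L^3}\le C\|w\|_{L^1\cap L^\infty}.
\end{equation}
We first show that the contact forces act as the gradient of $\theta b$.

\begin{lemma}\label{lem:force}
Let $w=\rho^r-\tilde\rho(t)$, where $\tilde\rho$ is deterministic with $0\le\tilde\rho\le1$ and $\int\tilde\rho(t)\le1$, and let $\zeta=\phi_{r\e}*v$. Then
\begin{equation}\label{eq:force}
\int_0^\tau\frac1N\sum_i\int_{\Omega_N}\nabla_if\cdot\zeta(x_i)\dd X\dd t=-\int_0^\tau\E_t\int_{\R^d}b\,\dv v\dd x\dd t+o(1).
\end{equation}
The same holds if $v$ is replaced by a fixed field in $C_c^\infty((0,T)\times\R^d;\R^d)$.
\end{lemma}

\begin{proof}
The kernel $\nabla^3(-\Delta)^{-1}\phi$ is smooth and decays like $|x|^{-d-1}$, so $|\nabla^2\zeta|\le C/(r\e)$. Since $|\zeta|\le C$, interpolation gives $|\nabla\zeta|\le C\e^{-1/2}$. By \eqref{eq:anchorbd},
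\begin{equation}\label{eq:shift}
|\zeta(\bar x_i)-\zeta(x_i)|\le C\e^{1/2}m_i,\qquad|\nabla\zeta(\bar x_i)-\nabla\zeta(x_i)|\le Cm_i/r .
\end{equation}
Replacing $\zeta(x_i)$ by $W_i=\zeta(\bar x_i)$ in \eqref{eq:force} thus costs at most $C\e^{1/2}\int_0^T(\mathcal I\,\E_tQ)^{1/2}\dd t=o(1)$.

We apply Lemma \ref{lem:ibp}. Taking into account the dependence of $\zeta$ on $X$, we have
\[
\dv W=\sum_i\tr\big(\nabla\zeta(\bar x_i)\sigma_i\big)+\frac1N\sum_i(\phi_{r\e}*\phi_{r\e})(\bar x_i-x_i).
\]
The last term is at most $C(r\e)^{-d}=CNr^{-d}$. Using \eqref{eq:shift} and then \eqref{eq:CZ}, we obtain
\[
\frac1N\dv W=\int\tr(\nabla v\,\Sigma^r)\dd x+O_\eta(Q/r)=\int b\,\dv v\dd x+O_\eta(Q/r)+O(\|\mathsf d\|_{L^{3/2}}).
\]
Corollary \ref{cor:oneblock} gives \eqref{eq:force}. For a fixed smooth field the proof is the same, and the last term of $\dv W$ is absent.
\end{proof}

Let now $(\rho,p)$ be a weak solution of \eqref{eq:macro} or \eqref{eq:diff}. Take $w=\rho^r-\rho(t)$, and set
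\[
G(t,X)=\frac12\int|v|^2\dd x=\frac12\|\rho^r-\rho(t)\|_{\dot H^{-1}}^2 .
\]
This is finite, also when $d=2$, because $w$ has mean zero and a finite first moment. Writing $v=\nabla\Psi$, we have $2G=\int\Psi w$, and $\Psi$ is Lipschitz by \eqref{eq:CZ}. Hence
\begin{equation}\label{eq:compare}
G\le CW_1(\rho_N,\rho(t))+Cr\e,\qquad\|\rho_N-\rho(t)\|_{H^{-d}}^2\le CG+o(1).
\end{equation}

\begin{proposition}[Stability]\label{prop:stab}
For $\tau\in[0,T]$,
\[
\E_\tau G\le\E_0G+C\int_0^\tau\big(\E_tG+\mathcal R\big)\dd t-\int_0^\tau\E_t\int(\theta b-p)(a-\rho)\dd x\dd t+o(1).
\]
\end{proposition}

\begin{proof}
We have $\nabla_iG=\zeta(x_i)/N$. The flux $\rho U-\nabla p$ belongs to $L^2((0,T)\times\R^d)$, so $G$ is absolutely continuous in time, with
\[
\partial_tG=-\int\rho U\cdot v+\int pw .
\]
We use $G$ as a test function in \eqref{eq:FP} and examine the three terms on the right.

Since $U$ is Lipschitz and $v$ is bounded, $\frac1N\sum_iU(x_i)\cdot\zeta(x_i)=\int\rho^rU\cdot v+O(r\e)$. Together with the first term of $\partial_tG$, this produces
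\begin{equation}\label{eq:drift}
\int w\,U\cdot v=\int\nabla U:\Big(v\otimes v-\frac12|v|^2I\Big)\le CG .
\end{equation}
When a single particle is moved along a segment, possibly through the others, $\rho^r$ remains bounded and so does $\zeta$. Therefore $|G(X^{i,y})-G(X)|\le C/N$, and $\E_t\mathcal JG\le C\mathcal R$. In the killed case $\mathcal JG=-QG\le0$.

By Lemma \ref{lem:force}, the diffusion term and the second term of $\partial_tG$ add up to
\[
-\int_0^\tau\E_t\int(\theta b-p)(\rho^r-\rho)\dd x\dd t+o(1).
\]
Finally, $\theta b-p$ is bounded in $L^2(f\dd X\dd x\dd t)$, while $\rho^r-a$ is $o(1)$ in this space by Corollary \ref{cor:oneblock}. So we may replace $\rho^r$ by $a$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fixed} and \ref{thm:pure}]
Both $(a,b)$ and $(\rho,p/\theta)$ belong to the monotone graph $\G$, so $(\theta b-p)(a-\rho)\ge0$. Proposition \ref{prop:stab}, Gr\"onwall's lemma and \eqref{eq:compare} give
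\[
\sup_{t\le T}\E_t\|\rho_N-\rho(t)\|_{H^{-d}}^2\le C\,\E_0W_1(\rho_N,\rho^0)+C\int_0^T\mathcal R\dd t+o(1).
\]
Only the last term depends on $r$, so it can be replaced by a term which vanishes as $N\to\infty$. With Proposition \ref{prop:entropy} this is Theorem \ref{thm:fixed}. In the killed case $\mathcal R=0$, and we obtain Theorem \ref{thm:pure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Now $(\rho,p)$ solves \eqref{eq:macro}. We have $p(a-\rho)\le p(1-\rho)=0$ and $\rho\le1$. Using \eqref{eq:eos} and $\log(2+b)\le|\log\theta|+\theta(2+b)$, we find
\[
-(\theta b-p)(a-\rho)\le\theta b(1-a)\le C\theta|\log\theta|\,a+C\theta^2ab .
\]
Corollary \ref{cor:oneblock} gives $\int_0^T\E_t\int a=T+o(1)$. To control $ab$, we apply Lemma \ref{lem:force} with $\tilde\rho=0$, and then Proposition \ref{prop:entropy}:
\[
\int_0^T\E_t\int ab=\int_0^T\E_t\int\rho^rb+o(1)\le C\int_0^T\sqrt{\mathcal I}\dd t+o(1)\le\frac C\theta+o(1).
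\]
The pressure term in Proposition \ref{prop:stab} is therefore at most $C\theta|\log\theta|+o(1)$. We conclude as in the previous proof.
\end{proof}

\section{Vanishing perturbation}\label{sec:joint}

\begin{proof}[Proof of Corollary \ref{cor:joint}]
The normalization of $S$ implies $\rho^0\le1$. The configuration \eqref{eq:loosen} belongs to $\Omega_N$, and its density equals $(N!)^{-1}(\theta^d|K|/N)^{-N}$ on its support. Its entropy is therefore at most $N(d|\log\theta|+C)$, so \eqref{eq:init} holds with $C_0$ independent of $N$ and $\theta$. We also have $W_1(\rho_N(0),\rho^0)\le C\theta+o(1)$ as $N\to\infty$. With $\eta=e^{-1/\theta^2}$, Proposition \ref{prop:entropy} bounds the expected fraction of relocated particles by $C\theta$.

Let $\theta_0\le\frac12$ be such that $e^{-1/\theta_0^2}\le\eta_0$. Theorem \ref{thm:main} applies to every sequence of parameters bounded away from zero. Hence for each $n$,
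\[
\limsup_{N\to\infty}\ \sup_{1/n\le\theta\le\theta_0}\Big(\sup_{t\le T}\E\|\rho_N(t)-\rho(t)\|_{H^{-d}}^2-C\theta|\log\theta|\Big)\le0 .
\]
Fix a sequence $(\xi_l)$ of divergence-free test fields which is dense in the divergence-free fields of $L^2((0,T)\times\R^d)$. In the same way, the last statement of Lemma \ref{lem:force} shows that $\langle\mathbf P_N,\xi_l\rangle\to0$, uniformly for $\theta\in[1/n,\theta_0]$. A diagonal argument provides $\underline\theta_N\to0$ such that, whenever $\underline\theta_N\le\theta_N\le\theta_0$, the estimate on $\rho_N$ holds and $\langle\mathbf P_N,\xi_l\rangle\to0$ for all $l$.

It remains to identify the limit of $\mathbf P_N$. For any test field $\xi$, Proposition \ref{prop:entropy} gives
\[
|\langle\mathbf P_N,\xi\rangle|^2\le\int_0^T\theta_N^2\,\mathcal I\dd t\ \int_0^T\E\int|\xi|^2\dd\rho_N\dd t\le C\int_0^T\!\!\int|\xi|^2\rho+o(1).
\]
So $\mathbf P_N$ is precompact in $\mathcal D'$, and every limit point $\mathbf P$ belongs to $L^2$ and is orthogonal to the divergence-free fields. Take $G=\frac1N\sum_i\psi(t,x_i)$ in \eqref{eq:FP}, with $\psi\in C_c^\infty$. The relocations contribute $O(\theta_N)$, and in the limit we get $\partial_t\rho+\dv(\rho U)=\dv\mathbf P$. Thus $\mathbf P-\nabla p$ is divergence-free and orthogonal to all divergence-free fields. It vanishes.
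\end{proof}

\appendix

\section{Weak solutions of the macroscopic equations}\label{app:pde}

We recall the standard argument for the well-posedness claimed after Definition \ref{def:weak}. Let $\Gamma$ be the graph relating $\rho$ and $p$ in \eqref{eq:macro} or \eqref{eq:diff}, completed by $\{0\}\times(-\infty,0]$. It is maximal monotone.

If $w$ is the difference of the densities of two solutions, then \eqref{eq:drift} and the monotonicity of $\Gamma$ give $\frac{\mathrm d}{\mathrm dt}\|w\|^2_{\dot H^{-1}}\le C\|w\|^2_{\dot H^{-1}}$. So $\rho$ is unique. The equation then determines $\Delta p$, and hence $p\in L^2(0,T;H^1)$.

For existence, write $\Gamma=\partial\mathcal E$ with $\mathcal E\ge0$ convex and $\mathcal E(0)=0$. Our assumptions on $\rho^0$ imply $\int\mathcal E(\rho^0)<\infty$. Let $\beta_n(s)$ be the sum of $s/n$ and the Yosida approximation of $\Gamma$ with parameter $1/n$, and let $\mathcal E_n(s)=\int_0^s\beta_n$. Then
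\[
\frac n2(s-1)_+^2\le\mathcal E_n(s)\le\mathcal E(s)+\frac{s^2}2,\qquad\text{and}\qquad0\le\beta_n(s)\le Cs\quad\text{for }0\le s\le\tfrac12,
\]
where we used \eqref{eq:eos} in the case of \eqref{eq:diff}. The uniformly parabolic equation $\partial_t\rho_n+\dv(\rho_nU)=\Delta p_n$, with $p_n=\beta_n(\rho_n)$, has a weak solution starting from $\rho^0$ which is a probability density at each time. Testing with $p_n$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int\mathcal E_n(\rho_n)+\frac12\int|\nabla p_n|^2\le C\int\rho_n^2\le C+C\int\mathcal E_n(\rho_n).
\]
Since $|\{\rho_n>\frac12\}|\le2$, the Faber--Krahn inequality applied to $(p_n-C)_+$ shows that $p_n$ is bounded in $L^2(0,T;H^1\cap L^1)$. The equation then bounds the first moments of $\rho_n$, and bounds $\partial_t\rho_n$ in $L^2(0,T;H^{-1})$. Along a subsequence, $\rho_n\to\rho$ in $C([0,T];H^{-1}_{\rm loc})$ and $p_n\rightharpoonup p$ in $L^2(0,T;H^1)$. The equation passes to the limit, and $\rho_np_n\to\rho p$ in the sense of distributions. For $(a,b)\in\Gamma$ we have $\beta_n(a+b/n)\to b$, so the monotonicity of $\beta_n$ gives $(p-b)(\rho-a)\ge0$. By maximality, $(\rho,p)\in\Gamma$ almost everywhere.

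\section{The deterministic system}\label{app:example}

The following example is in the spirit of \cite[Section 5]{MRSV11}. It shows that \eqref{eq:det} has no closed macroscopic limit when $d\ge2$, whatever the shape $S$.

Choose coordinates so that a point of $\partial K$ closest to the origin is $\alpha e_1$, with $\alpha>0$. The norm is differentiable there, with gradient $e_1/\alpha$. Fix a large $H$, and let $U(x)=-(x\cdot e_1)e_1$ for $|x\cdot e_1|\le H$. Let $\ell>\operatorname{diam}K$ be an integer such that $\alpha\ell^{d-1}<2H$, and let $N=n^d$, where $n$ is a multiple of $\ell$. In the box $[-H,H]\times[0,1]^{d-1}$ we place a square array of $(n/\ell)^{d-1}$ lines parallel to $e_1$, with spacing $\ell\e$. On each line we put $n\ell^{d-1}$ particles, at the midpoints of equal subintervals of $[-H,H]$.

Particles on different lines never touch. On each line the abscissas $s_1<s_2<\cdots$ contract by the factor $e^{-t}$ until their spacing reaches $\alpha\e$. They then stop, with the multipliers $\lambda_{i,i+1}=-\alpha\sum_{j\le i}s_j\ge0$. This solves \eqref{eq:det}, and $\rho_N(t)$ converges to the uniform probability density on
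\[
[-H_\ell(t),H_\ell(t)]\times[0,1]^{d-1},\qquad H_\ell(t)=\max\{He^{-t},\,\alpha\ell^{d-1}/2\}.
\]
The initial density and the velocity field do not depend on $\ell$, but the density $1/(\alpha\ell^{d-1})$ at which the motion stops does.

\end{document}
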